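# Finitely generated hereditary abelian categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Ext-finite hereditary abelian categories over an algebraically closed field which are generated by one object. We assume neither the noetherian property nor Serre duality. Up to derived equivalence, the connected ones are the nilpotent representations of finite quivers and the coherent sheaves over hereditary orders on non-singular projective curves. We deduce a structure theorem for arbitrary Ext-finite hereditary abelian categories, and a complete classification of those without exceptional objects.

## Notations and conventions

The field $k$ is algebraically closed, and categories are $k$-linear and essentially small. A *hereditary category* is an abelian category in which $\operatorname{Hom}$ and $\operatorname{Ext}^1$ are finite dimensional and the higher Ext groups vanish. We write $\hom$ and $\operatorname{ext}$ for the dimensions of $\operatorname{Hom}$ and $\operatorname{Ext}^1$, and put
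$$\chi=\hom-\operatorname{ext},\qquad (X,Y)=\chi(X,Y)+\chi(Y,X),\qquad q(X)=\chi(X,X),\qquad e(X)=\operatorname{ext}(X,X).$$
An object $X$ is a *brick* if $\operatorname{End}(X)=k$, *rigid* if $e(X)=0$, and *exceptional* if it is both. Two objects are *orthogonal* if $\operatorname{Hom}$ and $\operatorname{Ext}^1$ vanish in both directions. Perpendicular categories are taken with respect to both $\operatorname{Hom}$ and $\operatorname{Ext}^1$.

A full subcategory is *wide* if it is closed under kernels, cokernels and extensions. We write $\langle G\rangle$ for the smallest wide subcategory containing $G$. If $\langle G\rangle=\mathcal C$ we call $G$ a *generator* and say that $\mathcal C$ is *finitely generated*. Equivalently, $G$ generates $D^b(\mathcal C)$ as a thick subcategory.

For a quiver $Q$ we denote by $\operatorname{rep}(Q)$ the finite dimensional representations and by $\operatorname{nil}(Q)$ the nilpotent ones.

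## Introduction

Hereditary categories play the role of proper curves in non-commutative algebraic geometry. They have been classified under various additional hypotheses.

- Reiten and Van den Bergh [RV, Theorem B] classified those which are noetherian and satisfy Serre duality. They asked what remains true up to derived equivalence without the noetherian hypothesis.
- Happel [Ha] classified, up to derived equivalence, those with a tilting object.
- Van Roosmalen [vR] classified, up to derived equivalence, those which satisfy Serre duality and are *numerically finite*. This means that the Grothendieck group modulo the radical of $\chi$ is finitely generated.
- Elagin and Lunts [EL] and Elagin [El] described the wide subcategories of the coherent sheaves on a (weighted) projective curve. These need not satisfy Serre duality.

In this paper we remove both hypotheses of [RV]. We only ask for a generator, and every hereditary category is a directed union of subcategories which have one. The following connected categories are finitely generated.

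**(a)** $\operatorname{nil}(Q)$, for a finite connected quiver $Q$ with an oriented cycle. Most of these have no Serre functor.

**(b)** The hereditary categories derived equivalent to $\operatorname{rep}(Q)$, for a finite connected quiver $Q$ without oriented cycles.

**(c)** The hereditary categories derived equivalent to $\operatorname{coh}(\mathcal O)$, for a sheaf $\mathcal O$ of hereditary orders over a non-singular connected projective curve.

Our main result says that there are no others.

**Theorem A.** *A connected finitely generated hereditary category is of type* (a), (b) *or* (c).

Hence a finitely generated hereditary category is numerically finite and derived equivalent to a noetherian one. The categories of [Ha] and [vR] all occur in this list. Without a generator we obtain the following two results.

**Theorem B.** *Let $\mathcal C$ be a connected hereditary category.*

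1. *$\mathcal C$ is the directed union of its connected finitely generated wide subcategories, and each of them is of type* (a), (b) *or* (c).
2. *Assume that $\mathcal C$ is noetherian. Then either each of these subcategories is equivalent to some $\operatorname{nil}(Q)$, or there is one curve such that all sufficiently large ones are equivalent to $\operatorname{coh}(\mathcal O)$ for hereditary orders $\mathcal O$ over that curve.*

**Theorem C.** *A connected hereditary category without exceptional objects is either equivalent to $\operatorname{nil}(Q)$ for a possibly infinite quiver with a loop at every vertex, or derived equivalent to the coherent sheaves on a non-singular projective curve of positive genus.*

Under the assumption of Serre duality, Theorem C is [vR, Theorem 3].

The proof of Theorem A has the following steps.

1. In Chapter II we show that after passing to the perpendicular category of an exceptional sequence there are no nonzero projectives. It follows that $\mathcal C$ has a full exceptional sequence or that all its exceptional objects have finite length.
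2. In the second case we show in Chapter III that, after a further such passage, $-(G,-)$ is non-negative for a suitable generator $G$. This function replaces both the length and the Serre functor. It shows that after finitely many steps no exceptional objects are left.
3. In Chapter IV we classify the finitely generated categories without exceptional objects.
4. In Chapter V we put the exceptional objects back. The result is a length category, or else it is saturated and numerically finite, so that [vR] applies.

Thus we use the earlier classifications and do not reprove them. Steps 1 and 2, and the duality in §IV.1, are the main new ingredients. The change of heart by a spherical object in §IV.2 follows an idea of [vR]. The passage from an ample pair to a curve in §IV.3 follows [RV, §IV.4].

The generator cannot be omitted from Theorem A. Ringel [Ri] constructed hereditary categories with Serre duality which are not derived equivalent to noetherian ones. We do not enumerate the directed unions which occur in Theorem B. For noetherian categories with Serre duality such a list is given by [RV, Theorem B].

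## I. Preliminaries

Throughout the paper $\mathcal C$ is a hereditary category. In this chapter we collect some elementary lemmas, and we recall what we need about perpendicular and saturated categories.

### I.1. Morphisms and the Euler form

We use the following standard facts freely.

**(H1)** $\operatorname{Ext}^1$ is right exact in both variables. So $\operatorname{Ext}^1(X,Y)\to\operatorname{Ext}^1(U,V)$ is surjective for a subobject $U$ of $X$ and a quotient $V$ of $Y$. Every object of $D^b(\mathcal C)$ is the sum of its shifted cohomology objects. A wide subcategory $\mathcal W$ is hereditary, and $D^b(\mathcal W)$ is a thick subcategory of $D^b(\mathcal C)$ [Br].

**(H2)** The indecomposable summands of a rigid object are exceptional and can be ordered into an exceptional sequence. This follows from [HR, Lemma 4.1].

**(H3)** Every nonzero object has a brick which is both a subobject and a quotient. Indeed, the image of a non-invertible endomorphism has a smaller endomorphism ring.

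**(H4)** A hereditary length category is equivalent to $\operatorname{nil}(Q)$, where $Q$ has the simple objects as vertices and $\operatorname{ext}(S,T)$ arrows $S\to T$. This goes back to Gabriel; see [El, Theorem C]. The support of a rigid nilpotent representation contains no oriented cycle, since the orbit of such a representation is dense.

For $M\in D^b(\mathcal C)$ put $t(M)=\sum_i\dim\operatorname{Hom}(M,M[i])$. On $\mathcal C$ we have $t=2e+q$.

**Lemma I.1.1.** *If $M$ is the cone of a nonzero map $f:X\to Y$ in $D^b(\mathcal C)$, then $t(M)<t(X\oplus Y)$.*

*Proof.* The total dimension of $\operatorname{Hom}^*$ is subadditive on triangles in each variable. The inequality for $\operatorname{Hom}^*(M,Y)$ is strict because $\operatorname{Hom}(f,Y)\ne0$. ∎

The exact sequence in the next lemma is the one used by Happel and Ringel [HR].

**Lemma I.1.2.** *Let $f:X\to Y$ be a nonzero map between indecomposable objects which is neither injective nor surjective. Let $K,I,C$ be its kernel, image and cokernel. There is a non-split exact sequence*
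$$0\to X\to Z\oplus I\to Y\to0 .$$
*Moreover $\operatorname{ext}(Y,I)$ and $\operatorname{ext}(I,X)$ are smaller than $\operatorname{ext}(Y,X)$.*

*Proof.* By (H1), the extension $0\to I\to Y\to C\to0$ is the pushout of an extension $0\to X\to Z\to C\to 0$. The pushout square gives the sequence.

If it splits, then $X\to I$ or $X\to Z$ is a split monomorphism, because $\operatorname{End}(X)$ is local. Then $f$ is injective or $Y\cong I\oplus C$, and both are excluded. The class of the sequence is killed by the surjections from $\operatorname{Ext}^1(Y,X)$ to $\operatorname{Ext}^1(Y,I)$ and to $\operatorname{Ext}^1(I,X)$. ∎

**Lemma I.1.3.** *We have $\chi(T,C)\ge0\ge\chi(C,T)$ for all $T\in\mathcal C$ in each of the following cases.*

1. *There is a chain $X=X_0\supset X_1\supset\cdots$ with $X_n/X_{n+1}\cong C$ for all $n$.*
2. *$C$ is the cokernel of a monomorphism $\iota:X\to Y$, and there is also an epimorphism $p:X\to Y$.*

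*Proof.* In case 1 we have $[X_n]=[X]-n[C]$, while $\chi(T,X_n)\le\hom(T,X)$ and $\chi(X_n,T)\ge-\operatorname{ext}(X,T)$. Let $n$ go to infinity. In case 2, the subobjects $X_{n+1}=p^{-1}(\iota X_n)$ form a chain as in case 1. ∎

The following is a weak form of Mukai's lemma.

**Lemma I.1.4.** *If $0\to X'\to X\to X''\to0$ is exact and $\operatorname{Hom}(X',X'')=0$, then $e(X')$ and $e(X'')$ are at most $e(X)$.*

*Proof.* $\operatorname{Ext}^1(X'',X'')$ embeds in $\operatorname{Ext}^1(X,X'')$, which is a quotient of $\operatorname{Ext}^1(X,X)$. The other inequality is dual. ∎

### I.2. Perpendicular categories

We refer to [GL] for the constructions in this section. A *reduction* of $\mathcal C$ is a wide subcategory $\mathcal C'$ obtained by passing finitely many times from a category to $T^\perp$, with $T$ rigid.

By (H2), $\mathcal B={}^\perp\mathcal C'$ is generated by an exceptional sequence, and $\mathcal C'=\mathcal B^\perp$. So the inclusion of $D^b(\mathcal C')$ has a left adjoint $L$, and there are triangles $RX\to X\to LX$ with $RX\in D^b(\mathcal B)$.

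For $X\in\mathcal C$ and $Y\in\mathcal C'$, the space $\operatorname{Hom}(LX,Y[i])=\operatorname{Ext}^i(X,Y)$ vanishes unless $i=0,1$. Hence $LX=L_0X\oplus L_1X[1]$ with $L_1X$ projective in $\mathcal C'$. The functor $L_0$ is left adjoint to $\mathcal C'\subset\mathcal C$, and
$$\operatorname{Ext}^1(X,Y)\cong\operatorname{Ext}^1(L_0X,Y)\oplus\operatorname{Hom}(L_1X,Y).\tag{I.1}$$
If $G$ generates $\mathcal C$, then $L_0G\oplus L_1G$ generates $\mathcal C'$. If $L_1X=0$, then the kernel and cokernel of $X\to LX$ lie in $\mathcal B$.

**Lemma I.2.1.** *Assume that $\mathcal C'$ has no nonzero projectives, or that $\mathcal B$ is a Serre subcategory. Then $L$ restricts to an exact functor $\mathcal C\to\mathcal C'$ with kernel $\mathcal B$. In particular $\mathcal B$ is a Serre subcategory.*

*Proof.* $L_1X$ is projective in $\mathcal C'$ and is a subobject of $H^0(RX)\in\mathcal B$. So it vanishes in both cases. ∎

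**Lemma I.2.2.** *Let $\mathcal C'=T^\perp$ with $T$ rigid, and assume $\operatorname{Ext}^1(T,X)=0$ or $\operatorname{Ext}^1(X,T)=0$. Then $\operatorname{Ext}^1(X,X)\to\operatorname{Ext}^1(X,L_0X)$ is surjective. In particular*
$$e(L_0X)+\hom(L_1X,L_0X)\le e(X).$$

*Proof.* Let $0\to X\to\tilde X\to T^r\to0$ be the universal extension, where $r=\operatorname{ext}(T,X)$. Then $L_0X$ is the quotient of $\tilde X$ by the trace of $T$. Since $\operatorname{Ext}^1(X,T^r)=0$, the claim follows from (H1) and (I.1). ∎

### I.3. Saturated subcategories

A hereditary category is *saturated* if every cohomological functor of finite type on its derived category is representable. By [BK], a saturated category has a Serre functor, and a saturated triangulated subcategory is admissible. The categories of type (b) and (c) are saturated [RV, §V.1].

Saturatedness passes to direct summands, and from the components of a semiorthogonal decomposition to the whole category [BK]. For saturated components numerical finiteness passes to the whole category as well, since by adjunction a numerically trivial class in an admissible subcategory remains numerically trivial. In particular, a category with a full exceptional sequence is saturated and numerically finite.

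**Lemma I.3.1.** *Let $\mathcal C$ be connected, and let $\mathcal A$ be a Serre subcategory which is saturated and numerically finite. Then either $\mathcal A=\mathcal C$, or $\mathcal A\cong\operatorname{rep}(Q)$ for a finite quiver without oriented cycles.*

*Proof.* The members of an exceptional sequence are numerically independent. So by (H2), $\mathcal A$ has finitely many indecomposable projectives. Let $P$ be their sum. The quotients of sums of copies of $P$ form a Serre subcategory $\mathcal A_1\cong\operatorname{mod}\operatorname{End}(P)$, which is of the form $\operatorname{rep}(Q)$.

Let $\mathbb S$ be the Serre functor of $\mathcal A$. By [RV, §I.3], the indecomposable injectives of $\mathcal A$ are the summands of $\mathbb SP$, and they are the injective hulls of the simple objects of $\mathcal A_1$. A quotient of an injective is injective, so induction on $\hom(P,-)$ shows that all injectives lie in $\mathcal A_1$. They generate $\mathcal A_1$. Serre duality now gives $\mathcal A=\mathcal A_1\oplus\mathcal A_2$, where $\mathcal A_2=P^\perp$ has no nonzero projectives or injectives.

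Let $\lambda$ and $\rho$ be the left and right adjoints of $D^b(\mathcal A_2)\to D^b(\mathcal C)$. As in §I.2, $H^{-1}(\lambda X)$ is projective and $H^1(\rho X)$ is injective in $\mathcal A_2$. So $\lambda$ and $\rho$ restrict to exact functors $\mathcal C\to\mathcal A_2$.

Suppose $\rho Y=0$. The image $I$ of $Y\to\lambda Y$ lies in $\mathcal A_2$, so $I=\rho I$ is a quotient of $\rho Y=0$. Hence $\lambda Y=0$. Thus $\mathcal A_2^\perp\subset{}^\perp\mathcal A_2$, and $\mathcal A_2$ is a direct summand of $\mathcal C$. It is therefore $0$ or $\mathcal C$. ∎

## II. Removing the projective objects

In this chapter we show that a finitely generated hereditary category has a reduction without nonzero projectives. We use only reductions which do not increase the self-extensions of a generator $G$. They may enlarge $\operatorname{End}(G)$, and we start by bounding this growth.

### II.1. A bound on morphism spaces

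The first lemma is a categorical version of a familiar property of matrices of maximal rank in a linear space.

**Lemma II.1.1.** *A nonzero subspace $H\subset\operatorname{Hom}(X,Y)$ contains a map $f\neq0$ such that $g(\ker f)\subset\operatorname{im}f$ for all $g\in H$.*

*Proof.* Choose $f\in H$ such that $t(\operatorname{cone}f)$ is minimal. By Lemma I.1.1 we have $f\ne0$. Fix $g\in H$.

We embed $D^b(\mathcal C)$ in the derived category of $\operatorname{Ind}\mathcal C$ [KS, Theorem 15.3.1]. We replace $X,Y$ by injective resolutions and $f,g$ by chain maps. The cones $M_a$ of $f+ag$, for $a\in k$, have the same underlying graded object. Their differentials are $d+a\gamma$, where $\gamma$ is given by $g$.

Consider the complex $E=\operatorname{End}^\bullet(M_0)\otimes k[x]$ with differential $[d+x\gamma,-]$. It has a finite filtration whose factors are Hom complexes between $X$ and $Y$, tensored with $k[x]$. So $N=H^*(E)$ is a finitely generated $k[x]$-module, and
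$$t(M_a)=\dim\operatorname{coker}(x-a\mid N)+\dim\ker(x-a\mid N).$$
For general $a$ this is the rank of $N$. By minimality, $x$ acts injectively on $N$, so $N\to H^*(E/xE)$ is surjective.

Hence every chain endomorphism $\varepsilon$ of $M_0$ lifts to a cycle $\varepsilon+x\varepsilon_1+\cdots$, and $[\gamma,\varepsilon]$ is a boundary. So in the derived category $\gamma:M_0\to M_0[1]$ commutes with the projection of $M_0\cong\ker f[1]\oplus\operatorname{coker}f$ onto its first summand. Its component $\ker f\to\operatorname{coker}f$ must then vanish. This component is the map induced by $g$. ∎

Fix $G\in\mathcal C$. We call a map *negligible* if its image $I$ satisfies $\operatorname{Ext}^1(I,G)=0$ or $\operatorname{Ext}^1(G,I)=0$. Let $\mathcal J(X,Y)\subset\operatorname{Hom}(X,Y)$ be the span of the negligible maps.

**Proposition II.1.2.** *The codimension of $\mathcal J(G,G)$ in $\operatorname{End}(G)$ is bounded by a number $c(e)$ depending only on $e=e(G)$.*

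*Proof.* Let $X$ be a quotient and $Y$ a subobject of $G$. Then $\operatorname{ext}(G,X)$ and $\operatorname{ext}(Y,G)$ are at most $e$. Put $c_{-1}=0$ and $c_m=e^2(3e+2c_{m-1})$. We show by induction that $\mathcal J(X,Y)$ has codimension at most $c_m$ when $\operatorname{ext}(Y,X)\le m$. Then $c(e)=c_e$ will do.

At most $e$ indecomposable summands $X'$ of $X$ have $\operatorname{Ext}^1(G,X')\ne0$, and all maps starting in the other summands are negligible. The dual statement holds for $Y$. So it suffices to obtain the bound $3e+2c_{m-1}$ when $X$ and $Y$ are indecomposable.

Let $H$ be a complement to $\mathcal J(X,Y)$. If $H$ contains a monomorphism, then $\operatorname{Ext}^1(X,G)\ne0$. Choose a nonzero linear form $\eta$ on this space. The condition $\eta\circ\operatorname{Ext}^1(f,G)=0$ defines a subspace of codimension at most $e$, and by (H1) this subspace contains no monomorphism. We exclude epimorphisms dually. We obtain $H_0\subset H$ of codimension at most $2e$ containing neither monomorphisms nor epimorphisms.

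If $H_0\ne0$, choose $f\in H_0$ as in Lemma II.1.1. Write it as $X\xrightarrow{p}I\xrightarrow{i}Y$, with kernel $K$. Each $g\in H_0$ restricts to a map $K\to I$, and so gives a class in $\operatorname{Ext}^1(I,I)$. This space has dimension at most $e$. If the class vanishes, then $g|_K$ extends to a map $X\to I$, and hence
$$g\in i\circ\operatorname{Hom}(X,I)+\operatorname{Hom}(I,Y)\circ p .$$
By Lemma I.1.2 the induction hypothesis applies to the pairs $(X,I)$ and $(I,Y)$. Composition with $i$ or $p$ preserves negligible maps. Therefore $\dim H_0\le e+2c_{m-1}$. ∎

### II.2. Minimal generators

Let $G$ generate $\mathcal C$. We call $(\mathcal C,G)$ *minimal* if $e(G)\le e(G')$ for every generator $G'$ of every reduction of $\mathcal C$, including $\mathcal C$ itself. Every finitely generated category has a reduction with such a generator.

For a minimal pair, a rigid object $T$ is *neutral* if $\operatorname{Ext}^1(T,G)=0$ or $\operatorname{Ext}^1(G,T)=0$. Projective objects are neutral. A reduction $\mathcal C'$ is *good* if $L_1G=0$ and the map
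$$\operatorname{Ext}^1(G,G)\to\operatorname{Ext}^1(G,LG)=\operatorname{Ext}^1(LG,LG)$$
is bijective. In this case $(\mathcal C',LG)$ is again minimal, and its good reductions are good reductions of $(\mathcal C,G)$.

**Lemma II.2.1.** *Let $(\mathcal C,G)$ be minimal and let $T$ be neutral. There is a good reduction with $LT=0$.*

*Proof.* We first claim that $e(X)\ge e(G)$ whenever some reduction is generated by $X\oplus P$, with $P$ projective in that reduction. Choose such data with $e(X)$ minimal, and pass to $P^\perp$. This category is generated by $L_0X\oplus L_1X$. Lemma I.2.2 and minimality give $\operatorname{Hom}(L_1X,L_0X)=0$. So $L_0X$ lies in the reduction $(L_1X)^\perp$ and generates it. Thus $e(G)\le e(L_0X)\le e(X)$.

Now pass from $\mathcal C$ to $T^\perp$. By the claim and Lemma I.2.2, we have $\operatorname{Hom}(L_1G,L_0G)=0$, and $\operatorname{Ext}^1(G,G)\to\operatorname{Ext}^1(G,L_0G)$ is bijective. So the perpendicular category of $L_1G$ in $T^\perp$ is a good reduction. ∎

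**Lemma II.2.2.** *Let $(\mathcal C,G)$ be minimal. There is a good reduction such that $L$ kills $\mathcal J(G,G)$.*

*Proof.* We kill finitely many negligible maps spanning $\mathcal J(G,G)$, one at a time. Suppose that we have reached a good reduction $\mathcal C'$. Let $I$ be the image of the next map. Then $I$ is a subobject of $G$, and $L_0I$ is a quotient of $LG$.

The surjection $\operatorname{Ext}^1(G,G)\to\operatorname{Ext}^1(G,L_0I)$ factors through $\operatorname{Ext}^1(G,I)$. The surjection $\operatorname{Ext}^1(G,G)\to\operatorname{Ext}^1(I,LG)$ factors through $\operatorname{Ext}^1(I,G)$. So one of the two targets vanishes. Both targets surject onto $\operatorname{Ext}^1(I,L_0I)$.

By (I.1), $L_0I$ is therefore rigid and neutral for $(\mathcal C',LG)$. Lemma II.2.1 gives a further good reduction in which $L_0I$, and hence our map, is killed. ∎

We can now prove the main result of this chapter.

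**Theorem II.2.3.** *A finitely generated hereditary category has a reduction with a generator $G$ such that $\operatorname{Ext}^1(E,G)\ne0\ne\operatorname{Ext}^1(G,E)$ for all its exceptional objects $E$. This reduction has no nonzero projectives.*

*Proof.* Assume the contrary, and start with a minimal pair $(\mathcal C,G)$. By the two lemmas there is a strictly decreasing sequence of good reductions $(\mathcal C_m,G_m)$ such that each map $\operatorname{End}(G_m)\to\operatorname{End}(G_{m+1})$ has rank at most $c(e(G))$. Put
$$\Phi^i(X)=\varinjlim\operatorname{Ext}^i(X,G_m).$$
Then $\Phi^1(G)=\operatorname{Ext}^1(G,G)$, and $\Phi^0(G)=\varinjlim\operatorname{End}(G_m)$ is finite dimensional. After replacing $(\mathcal C,G)$ by a later term, we may assume that $\operatorname{End}(G)\to\Phi^0(G)$ is surjective.

Let $\mathfrak a$ be the kernel of this map, and let $W\subset G$ be the sum of the images of the elements of $\mathfrak a$. There is an epimorphism $p:G^r\to W$. Let $U_m\in{}^\perp\mathcal C_m$ be the kernel of $G\to G_m$. For large $m$ we have $W\subset U_m$. It follows that $\operatorname{Hom}(G,W)=\mathfrak a$.

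*Step 1.* $\varinjlim\operatorname{Ext}^1(G,U_m)=0$.

A class in $\operatorname{Ext}^1(G,U_m)$ vanishes in $\operatorname{Ext}^1(G,G_m)$, and hence in $\operatorname{Ext}^1(G,G)$. So it comes from a map $G\to G/U_m\subset G_m$. Since $\operatorname{End}(G)\to\Phi^0(G)$ is surjective, the induced map $G\to G/U_{m'}$ lifts to $G$ for large $m'$. The class then vanishes in $\operatorname{Ext}^1(G,U_{m'})$.

*Step 2.* $\operatorname{Ext}^1(G,W)=0$.

By Step 1, a class $\xi$ in this space has the form $\delta\phi$ for some large $m$, where $\phi:G\to U_m/W$ and $\delta\in\operatorname{Ext}^1(U_m/W,W)$. By (H1) we may write $\delta=p\delta'$.

As $W\subset U_m$, we have $\operatorname{Ext}^1(W,\mathcal C_m)=0$. By (I.1) the image of $W$ in $D^b(\mathcal C_m)$ is therefore a projective object of $\mathcal C_m$. Lemma II.2.1 gives a good reduction of $\mathcal C_m$ which kills it.

This reduction kills $W$ and $U_m$, hence $U_m/W$, hence $\delta'\phi\in\operatorname{Ext}^1(G,G^r)$. Since it is good, $\delta'\phi=0$. So $\xi=0$.

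*Step 3.* The maps $G/W\to G_m$ give a morphism of cohomological functors $\operatorname{Ext}^i(-,G/W)\to\Phi^i$. By Step 2 it is an isomorphism at $G$. Since $G$ is a generator, it is an isomorphism everywhere.

The $\Phi^i$ vanish on ${}^\perp\mathcal C_m$, so $G/W\in\mathcal C_m$. In particular $U_m\to G/W$ is zero. Thus for large $m$ we have $W=U_m$ and $G_m\cong G/W$. So $\mathcal C_m=\langle G/W\rangle$ for all large $m$, which is a contradiction. ∎

**Corollary II.2.4.** *Let $\mathcal C$ be connected and finitely generated, with no full exceptional sequence. Then the following holds.*

**(F)** *Every exceptional object has finite length.*

*Proof.* Let $E$ be exceptional. Choose a reduction $\mathcal C'$ of $E^\perp$ without nonzero projectives. By Lemma I.2.1, $\mathcal B={}^\perp\mathcal C'$ is a Serre subcategory. It contains $E$ and has a full exceptional sequence, so $\mathcal B\ne\mathcal C$. By Lemma I.3.1 it is a length category. ∎

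## III. The symmetric Euler form

In this chapter $\mathcal C$ is finitely generated and satisfies (F). These properties pass to reductions. We show that some reduction has no exceptional objects.

Let $Q$ be the quiver whose vertices are the exceptional simple objects, with $\operatorname{ext}(S,T)$ arrows $S\to T$. Let $\mathcal N$ be the Serre subcategory generated by these objects. By (F) and (H4), $\mathcal N$ contains all exceptional objects. We call $X$ *clean* if $\operatorname{Hom}(\mathcal N,X)=0=\operatorname{Hom}(X,\mathcal N)$.

### III.1. Clean generators

**Proposition III.1.1.** *Some reduction of $\mathcal C$ has a generator which is clean in that reduction.*

*Proof.* We may assume that $\mathcal C$ has a generator $G$ as in Theorem II.2.3. If $S_1\oplus\cdots\oplus S_n\subset G$ with $S_i\in Q$, then $n\le\sum\operatorname{ext}(S_i,G)\le e(G)$. The dual statement holds for quotients. So the set $\Sigma_0$ of vertices which are subobjects or quotients of $G$ is finite.

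Choose a finite set of vertices $\Sigma_1\supset\Sigma_0$ with the following property: whenever $Q$ has a non-trivial path from $S$ to $T$, with $S,T\in\Sigma_0$, there is such a path inside $\Sigma_1$. Let $\Gamma_1$ be a maximal subset of $\Sigma_1$ containing no oriented cycle, and put $\Delta=\Sigma_1\setminus\Gamma_1$.

We claim that the subobjects $U\subset G$ which lie in $\mathcal N$ and have no composition factor in $\Delta$ have bounded length. Call a vertex $S$ *unbounded* if the multiplicities $[U:S]$ are unbounded. For $T\in Q$ we have
$$[U:T]-\sum_S[U:S]\operatorname{ext}(S,T)=\chi(U,T)\ge-\operatorname{ext}(G,T).$$
So the successors of an unbounded vertex are unbounded. Furthermore $\chi(U,G)\ge-e(G)$, and $\chi(S,G)\le-1$ for $S\notin\Sigma_0$. So if the claim fails, some vertex of $\Sigma_0$ is unbounded.

An unbounded vertex occurs in $U/\operatorname{soc}U$ for some $U$, since the socle multiplicities are bounded. It therefore has a non-trivial path to a vertex of $\Sigma_0$. Repeating this, we find an oriented cycle of unbounded vertices in $\Sigma_1$. This cycle avoids $\Delta$, contrary to the choice of $\Gamma_1$. The claim follows.

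So there is a largest such subobject $U$. Dually there is a largest quotient $V$ of $G$ with the same properties. Let $\Sigma$ consist of $\Sigma_1$ and the composition factors of $U$ and $V$. Enlarge $\Gamma_1$ to a maximal subset $\Gamma\subset\Sigma$ containing no oriented cycle. Then $\Gamma\cap\Delta=\emptyset$.

The objects of $\Gamma$ can be ordered into an exceptional sequence, and they generate a Serre subcategory $\mathcal B$. By Lemma I.2.1, $L:\mathcal C\to\mathcal B^\perp$ is exact. We show that the generator $LG$ is clean.

Let $S'$ be exceptional and simple in $\mathcal B^\perp$. Then $S'\in\mathcal N$, and by exactness of $L$ exactly one of its composition factors $S$ lies outside $\Gamma$. For $T\in\Gamma$ we have $\chi(T,S')=0$, that is,
$$[S':T]=\sum_{T'}\operatorname{ext}(T,T')[S':T'].$$
So $T$ occurs in $S'$ as soon as it has an arrow to a composition factor of $S'$. If $S$ were in $\Sigma$, it would lie on a cycle in $\Gamma\cup\{S\}$, and this cycle would lie in the support of $S'$. This contradicts (H4). Thus $S\notin\Sigma$.

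Suppose $S'\subset LG$. The kernel and cokernel of $G\to LG$ lie in $\mathcal B$. So the inverse image of $S'$ in $G$ has its composition factors in $\Gamma\cup\{S\}$, and $S$ occurs among them. It is then contained in $U$, which contradicts $S\notin\Sigma$. If $S'$ is a quotient of $LG$, we get the same contradiction from the image of $G\to S'$ and the maximality of $V$. ∎

### III.2. Negativity

In this section we assume that $\mathcal C$ has a clean generator $G$. For $S\in Q$ we then have $\chi(S,G)\le-1$ and $\chi(G,S)\le-1$.

If $U\subset X$ and $U\in\mathcal N$, then $\operatorname{length}U\le-\chi(U,G)\le\operatorname{ext}(X,G)$. So every object has a largest subobject in $\mathcal N$, and dually a largest quotient in $\mathcal N$. Let $X^\flat$ be obtained from $X$ by dividing by the largest subobject in $\mathcal N$, and then taking the kernel of the map to the largest quotient in $\mathcal N$. The object $X^\flat$ is clean, and $e(X^\flat)\le e(X)$ by Lemma I.1.4. The construction commutes with direct sums.

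The complex in the next proof is modelled on the one used for Nakajima's quiver varieties [Na].

**Lemma III.2.1.** *If $\operatorname{Hom}(\mathcal N,K)=0$ and $\operatorname{Hom}(C,\mathcal N)=0$, then $(K,C)\le(K^\flat,C^\flat)$.*

*Proof.* We have exact sequences
$$0\to K^\flat\to K\to V\to0,\qquad 0\to W\to C\to C^\flat\to0$$
with $V,W\in\mathcal N$. View $V$ and $W$ as representations of a finite full subquiver of $Q$, with vertices $S_i$ and dimension vectors $(v_i)$ and $(w_i)$. Consider the complex
$$\bigoplus_iV_i\otimes W_i\xrightarrow{\ \alpha\ }\bigoplus_{a:i\to j}\bigl(V_j\otimes W_i\ \oplus\ V_i\otimes W_j\bigr)\xrightarrow{\ \beta\ }\bigoplus_jV_j\otimes W_j .$$
Here $\alpha$ has components $(V_a\otimes1,\,1\otimes W_a)$ and $\beta$ has components $(1\otimes W_a,\,-V_a\otimes1)$. The Euler characteristic of this complex is $(V,W)$.

The kernel of $\alpha$ lies in $\bigoplus(\operatorname{soc}V)_i\otimes W_i$. The cokernel of $\beta$ is a quotient of $\bigoplus V_i\otimes(\operatorname{top}W)_i$. The hypotheses give $\hom(S_i,V)\le\operatorname{ext}(S_i,K^\flat)$ and $\hom(W,S_i)\le\operatorname{ext}(C^\flat,S_i)$. Hence
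$$(V,W)\le\sum_iw_i\operatorname{ext}(S_i,K^\flat)+\sum_iv_i\operatorname{ext}(C^\flat,S_i)\le-(K^\flat,W)-(V,C^\flat).$$
By bilinearity this is the assertion. ∎

**Theorem III.2.2.** *If $X$ is clean, then $(X,Y)\le0$ for all $Y\in\mathcal C$.*

*Proof.* This is clear for $Y\in\mathcal N$, so we may assume that $Y$ is clean. We use induction on $e(X\oplus Y)$. By bilinearity we may assume that $X$ and $Y$ are indecomposable. They are not exceptional, so $e(X)>0$ and $e(Y)>0$.

*Case 1. Some nonzero map between $X$ and $Y$ is neither injective nor surjective.*

By symmetry let it be $f:X\to Y$, and use the notation of Lemma I.1.2. Since $[X]=[K]+[I]$, $[Y]=[I]+[C]$ and $[Z]=[K]+[I]+[C]$, we have
$$(X,Y)=(Z,I)+(K,C),\qquad q(K\oplus C)=q(X\oplus Y)-2(Z,I).$$
The object $Z\oplus I$ is clean, being an extension of $Y$ by $X$. It has the same class as $X\oplus Y$, and it is the cone of a nonzero map $Y[-1]\to X$. So $e(Z\oplus I)<e(X\oplus Y)$ by Lemma I.1.1. By induction $(Z,I)\le0$.

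Lemma I.1.1 applied to $f$ gives $t(K\oplus C)<t(X\oplus Y)$. Using $t=2e+q$, we obtain
$$e(K^\flat\oplus C^\flat)\le e(K\oplus C)<e(X\oplus Y)+(Z,I)\le e(X\oplus Y).$$
By Lemma III.2.1 and induction, $(K,C)\le(K^\flat,C^\flat)\le0$. Thus $(X,Y)\le0$.

*Case 2. All nonzero maps between $X$ and $Y$ are injective or surjective.*

Suppose $(X,Y)>0$. By symmetry we may assume $\hom(X,Y)>\operatorname{ext}(Y,X)$. Choose a nonzero linear form $\eta$ on $\operatorname{Ext}^1(X,X)$. The linear map
$$\operatorname{Hom}(X,Y)\to\operatorname{Ext}^1(Y,X)^*,\qquad f\mapsto\eta\circ\operatorname{Ext}^1(f,X),$$
has a nonzero kernel, and this kernel contains no monomorphism. So there is a non-invertible epimorphism $p:X\to Y$. Dually there is a non-invertible monomorphism $\iota:X\to Y$.

If $u$ were a nonzero nilpotent endomorphism of $X$, then $\iota u$ would be nonzero and neither injective nor surjective. So $X$ is a brick, and dually so is $Y$. Lemma I.1.3 gives $q(\operatorname{coker}\iota)=0$. Therefore
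$$(X,Y)=q(X)+q(Y)=2-e(X)-e(Y)\le0,$$
which is a contradiction. ∎

**Corollary III.2.3.** *A finitely generated hereditary category satisfying* (F) *has a reduction without exceptional objects.*

*Proof.* By Proposition III.1.1 we may assume that there is a clean generator $G$. The additive function $\ell=-(G,-)$ is non-negative, and it is positive on the vertices of $Q$. Every simple object is a subquotient of $G$, since the Serre subcategory generated by $G$ is $\mathcal C$. So $Q$ has at most $\ell(G)$ vertices.

The classes of all exceptional objects lie in the span of these vertices. Hence exceptional sequences have bounded length, and successive reductions by exceptional objects must stop. ∎

## IV. Categories with no exceptional objects

In this chapter $\mathcal C$ is connected, has a generator $G$, and has no exceptional objects. We prove the following.

**Theorem IV.** *Either $\mathcal C$ is a length category, or it is derived equivalent to the coherent sheaves on a non-singular projective curve of positive genus.*

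All objects are now clean, so $(X,Y)\le0$ for all $X$ and $Y$. Put $\ell=-(G,-)$, and let $\mathcal Z$ be the Serre subcategory on which $\ell$ vanishes. For $Z\in\mathcal Z$, the non-negative additive function $-(Z,-)$ vanishes on $G$, and hence everywhere. So
$$\mathcal Z=\{Z\mid (Z,-)=0\}.$$
If $\mathcal Z=0$, then $\ell$ bounds the length and we are done. Otherwise $\mathcal Z$ contains a brick $S$, and $e(S)=1$.

We will use the following remark twice:

(IV.1) *a brick $J$ with $\chi(-,J)\ge0$ is simple.*

Indeed, a proper nonzero quotient $V$ of $J$ has $\operatorname{Hom}(V,J)=0$ and $\operatorname{ext}(V,J)\ge e(V)>0$.

### IV.1. Spherical objects

We first recover Serre duality for the bricks in $\mathcal Z$.

**Proposition IV.1.1.** *For a brick $S\in\mathcal Z$ and $X\in\mathcal C$, the composition pairings*
$$\operatorname{Hom}(X,S)\times\operatorname{Ext}^1(S,X)\to\operatorname{Ext}^1(S,S)\leftarrow\operatorname{Ext}^1(X,S)\times\operatorname{Hom}(S,X)$$
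*are perfect.*

*Proof.* Call a nonzero map $X\to S$ or $S\to X$ *degenerate* if it lies in the kernel of its pairing. Since $(S,X)=0$, it suffices to show that there are no degenerate maps.

Let $S$ and $J$ be bricks in $\mathcal Z$. We call a monomorphism $J\to S$ *bad* if $\operatorname{Ext}^1(S,J)\to\operatorname{Ext}^1(S,S)$ is zero, and we give it the weight $\operatorname{ext}(S,J)$. Dually, an epimorphism $S\to J$ is bad if $\operatorname{Ext}^1(J,S)\to\operatorname{Ext}^1(S,S)$ is zero, and its weight is $\operatorname{ext}(J,S)$. Bad maps are not invertible, so there are no nonzero maps in the opposite direction.

Applying (H3) to the image of a degenerate map, we obtain the following.

(i) A degenerate map $X\to S$ yields a bad monomorphism $X/X'\to S$, of weight $\operatorname{ext}(S,X)-\operatorname{ext}(S,X')$.

(ii) A degenerate map $S\to X$ yields a bad epimorphism $S\to J$ with $J\subset X$, of weight $\operatorname{ext}(X,S)-\operatorname{ext}(X/J,S)$.

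Assume that bad maps exist, and let $m$ be their minimal weight. Passing to the opposite category if necessary, we have a bad epimorphism $S\to J$ of weight $m$. Let $K$ be its kernel. Then $\operatorname{ext}(K,S)=1$, and
$$\operatorname{ext}(S,K)=-\chi(S,K)=\chi(K,S)=-\chi(J,S)=m .$$
Hence $\hom(K,S)=m+1>\operatorname{ext}(S,K)$.

So (i) applies to $X=K$. By minimality $\operatorname{Ext}^1(S,X')=0$. Since $X'\subset S$, the object $X'$ is rigid, hence zero. Thus $K$ is a brick.

By the same inequality, (ii) applies to the brick $K$ and $X=S$. We get a bad epimorphism $K\to J'\subset S$ of weight $m$, with $\operatorname{Ext}^1(S/J',K)=0$. Then $\operatorname{Ext}^1(S/J',J')=0$, so $J'=S$.

We now have a monomorphism $K\to S$ with cokernel $J$, and also an epimorphism $K\to S$. By Lemma I.1.3 and (IV.1), $J$ is simple. We have shown that the target of every bad epimorphism of weight $m$ is simple. Applied to $K\to S$, this says that $S$ is simple. This is absurd, as $K$ and $J$ are nonzero. ∎

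Thus $S$ is a $1$-spherical object of $D^b(\mathcal C)$. By [ST] (see [HKP, §3] for this generality), the inverse twist $\sigma=\sigma_S$ is an autoequivalence. It comes with natural triangles
$$\sigma X\to X\to\operatorname{Hom}^*(X,S)^*\otimes S ,$$
and it fixes $S$ and the objects orthogonal to $S$, up to isomorphism.

The category $\mathcal T=\langle S\rangle$ is equivalent to the nilpotent finite dimensional $k[x]$-modules. Let $S_n$ be its indecomposable object of length $n$.

**Lemma IV.1.2.** *Let $X\in\mathcal C$ be indecomposable and not in $\mathcal T$, and assume $\operatorname{Hom}(S,X)\ne0$.*

1. *$\operatorname{Hom}(X,S)=0$.*
2. *Every indecomposable $Y\in\mathcal C$ with $\operatorname{Hom}(Y,S)\ne0$ embeds in an object of $\mathcal T$.*

*Proof.* Let $M$ be any indecomposable object of $\mathcal C$ outside $\mathcal T$. We claim that all maps $M\to S_n$ lift to $S_{n+1}$, and that all maps $S_n\to M$ extend to $S_{n+1}$.

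Take $n$ minimal such that this fails. By duality, say that $\phi:M\to S_n$ does not lift. Its obstruction in $\operatorname{Ext}^1(M,S)$ pairs non-trivially with some $\psi:S\to M$, so $\phi\psi\ne0$. By minimality $\psi$ extends to $\psi':S_n\to M$. Then $\phi\psi'$ is an automorphism of $S_n$, and $M\cong S_n$. This proves the claim.

It follows that $\operatorname{ext}(M,S_n)=n\operatorname{ext}(M,S)$. It also follows that every composition $T\to M\to S$ with $T\in\mathcal T$ is zero, since $M\to S$ lifts to $S_n$ with $n$ larger than the length of $T$.

Now let $Y\notin\mathcal T$ be indecomposable with $v=\hom(Y,S)>0$. We show that $\sigma^nY\notin\mathcal C$ for some $n>0$. Otherwise each map $\sigma^{n+1}Y\to\sigma^nY$ has cokernel $S^v$. The kernel of $\sigma^nY\to Y$ lies in $\mathcal T$, so it maps to zero in this cokernel. The images $Y_n\subset Y$ of the $\sigma^nY$ therefore satisfy $Y_n/Y_{n+1}\cong S^v$. Hence
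$$\operatorname{ext}(X,Y)\ge\operatorname{ext}(X,Y/Y_n)=nv\hom(S,X)$$
for all $n$, which is impossible.

1. We have $\operatorname{Ext}^1(X,S)\ne0$ by duality, so $H^0(\sigma X)\ne0$. Since $\sigma X$ is indecomposable, it lies in $\mathcal C$. By induction all $\sigma^nX$ lie in $\mathcal C$. So $Y=X$ cannot satisfy $\hom(Y,S)>0$.

2. We may assume $Y\notin\mathcal T$. By 1 and duality, $\operatorname{Hom}^*(Y,S)$ is concentrated in degree zero. So the cone of $\sigma^nY\to Y$ is an object $T\in\mathcal T$. Choose $n$ with $\sigma^nY\notin\mathcal C$. Since $\sigma^nY$ is indecomposable, the map $Y\to T$ is injective. ∎

### IV.2. Changing the heart

Fix a brick $S\in\mathcal Z$. Let $\mathcal V$ be the class of indecomposable objects $X\in D^b(\mathcal C)$ outside $D^b(\mathcal T)$ with $\operatorname{Hom}(X,S)\neq0$. It lies in $\mathcal C\cup\mathcal C[-1]$.

By Lemma IV.1.2, $\operatorname{Hom}^*(X,S)$ is concentrated in degree zero for $X\in\mathcal V$. Every indecomposable object lies in $D^b(\mathcal T)$, or in a shift of $\mathcal V$, or is orthogonal to $S$. If $\mathcal V$ is empty, then $\mathcal C=\mathcal T$ by connectedness, and we are done. So we assume that $\mathcal V$ is not empty.

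A *path* is a sequence of indecomposable objects in which each step is a nonzero map or the shift $[1]$. Let $\mathcal U$ be the class of end points of paths starting in $\mathcal V$. Let $\mathcal H$ be the additive closure of $\mathcal U\setminus\mathcal U[1]$.

**Lemma IV.2.1.** *$\mathcal H$ is a hereditary category with $D^b(\mathcal H)\cong D^b(\mathcal C)$. It contains $\mathcal V$ and $\mathcal T$. Each of its indecomposable objects is reached from $\mathcal V$ by a path in $\mathcal H$.*

*Proof.* A nonzero non-invertible map $X\to Y$ between indecomposables gives a path from $Y$ to $X[1]$, through a summand of its cone. So by connectedness every indecomposable object has a shift in $\mathcal U$. It also has a shift outside $\mathcal U$, since $\mathcal U\subset\bigcup_{i\ge-1}\mathcal C[i]$.

Thus every indecomposable has a shift in $\mathcal H$, and $\operatorname{Hom}(\mathcal H,\mathcal H[i])=0$ for $i<0$. By [CR, Theorems 2.3 and 3.3], these two conditions imply that $\mathcal H$ is a hereditary heart with the same derived category. The last assertion is clear from the definition.

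Suppose that there is a path from $X\in\mathcal V[1]$ to $\mathcal V\cup\{S\}$. Comparing degrees, we see that it lies in $\mathcal C$. We have $\operatorname{Hom}(S,X)\ne0$, so Lemma IV.1.2(2) applies. It shows that the indecomposables of $\mathcal C$ admitting a nonzero map to $S$ are closed under predecessors in $\mathcal C$. So $\operatorname{Hom}(X,S)\ne0$, contradicting Lemma IV.1.2(1). Hence $\mathcal V$ and $S$, and therefore $\mathcal T$, lie in $\mathcal H$. ∎

The category $\mathcal H$ is connected, is finitely generated and has no exceptional objects. From now on we work in $\mathcal H$, and $\ell$ and $\mathcal Z$ refer to $\mathcal H$. The function
$$r=\chi(-,S)=-\chi(S,-)$$
is non-negative on $\mathcal H$. Among the indecomposables it is positive exactly on $\mathcal V$.

Choose an indecomposable $F$ with $r(F)>0$ such that $(\ell+r)(F)$ is minimal among all objects with $r>0$. By a *point* we mean a brick $S'$ with $\ell(S')=r(S')=0$ which is not orthogonal to $F$. For example, $S$ is a point.

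**Lemma IV.2.2.**

1. *Every point $S'$ is a simple quotient of $F$, and the objects $\sigma_{S'}^nF$, $n\ge0$, form a descending chain of subobjects of $F$. An indecomposable object containing $S'$ lies in $\langle S'\rangle$.*
2. *Every proper quotient of $F$ lies in the Serre subcategory $\mathcal H_0$ generated by the points.*

*Proof.* 1. A point $S'$ is isomorphic or orthogonal to $S$. So $\sigma_{S'}$ fixes $S$, and hence preserves $\mathcal V$ and $\mathcal H$. By Proposition IV.1.1 and Lemma IV.1.2, exactly one of $\operatorname{Hom}(F,S')$ and $\operatorname{Hom}(S',F)$ is nonzero.

In the first case the triangles give exact sequences
$$0\to\sigma_{S'}^{n+1}F\to\sigma_{S'}^nF\to S'^{\,v'}\to0,\qquad v'=\hom(F,S').$$
By Lemma I.1.3 we have $\chi(-,S')\ge0$, so $S'$ is simple by (IV.1). An indecomposable $X\notin\langle S'\rangle$ with $\operatorname{Hom}(S',X)\ne0$ would have $\chi(X,S')<0$, by Lemma IV.1.2.

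In the second case the dual argument gives $\operatorname{Hom}(X,S')=0$ for all indecomposable $X\notin\langle S'\rangle$. Then no path in $\mathcal H$ leads from $\mathcal V$ to $S'$. This contradicts Lemma IV.2.1.

2. Let $0\ne F'\subset F$. By minimality, $\ell+r$ vanishes on $F'$ or on $F/F'$. In the first case a brick in $F'$ would be a point contained in $F$, which 1 excludes.

In the second case let $Z$ be an indecomposable summand of $F/F'$. Let $S'$ be a brick which is both a subobject and a quotient of $Z$. Then $S'$ is a point, and $Z\in\langle S'\rangle$. ∎

### IV.3. Construction of the curve

Put $F_n=\sigma^nF\subset F$ and $v=r(F)$. Then
$$\chi(F_n,X)=\chi(F,X)+nv\,r(X).\tag{IV.2}$$
By Lemma IV.2.2, a nonzero map from a subobject of $F$ to an indecomposable object outside $\mathcal H_0$ is injective.

By naturality, a map $a:F_m\to F$ restricts to $\sigma^na:F_{m+n}\to F_n$. So composition makes
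$$\Lambda=\bigcup_n\Lambda_n,\qquad\Lambda_n=\operatorname{Hom}(F_n,F),$$
a filtered algebra. It is a domain, since nonzero maps $F_m\to F$ are injective. By (IV.2) and the bound $\operatorname{ext}(F_n,F)\le e(F)$, the dimension of $\Lambda_n$ grows linearly. In particular $\Lambda$ is infinite dimensional, so every finite dimensional $\Lambda$-module is killed by a nonzero element.

For $X\in\mathcal H$, the space $\varinjlim\operatorname{Ext}^1(F_n,X)$ is a finite dimensional $\Lambda$-module. By (H1) every nonzero element of $\Lambda$ acts surjectively on it. So it vanishes, and
$$\operatorname{Ext}^1(F_n,X)=0\qquad\text{for }n\gg0.\tag{IV.3}$$

**Lemma IV.3.1.** *The Serre subcategory $\mathcal H'$ generated by $F$ is all of $\mathcal H$. In particular $\mathcal H$ is noetherian.*

*Proof.* By Lemma IV.2.2, $F$ is noetherian and $\mathcal H'$ is the wide subcategory generated by $F$ and $\mathcal H_0$.

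Let $X\notin\mathcal H_0$ be indecomposable with $r(X)=0$. We claim that $X$ is orthogonal to $\mathcal H'$. Nonzero subobjects of $F$ have $r=v>0$. So there are no nonzero maps between them and $X$, in either direction.

For a point $S'$ we have $\operatorname{Hom}(S',X)=0$, and hence for all $n$
$$0\ge\chi(\sigma_{S'}^nF,X)=\chi(F,X)+n\hom(F,S')\hom(X,S').$$
So $\operatorname{Hom}(X,S')=0$. By duality, $X$ is orthogonal to $\mathcal H_0$.

Now (IV.3) gives $\operatorname{Ext}^1(F,X)=0$. Every nonzero $a:F_m\to F$ has cokernel in $\mathcal H_0$, so it induces a bijection $\operatorname{Ext}^1(X,F_m)\to\operatorname{Ext}^1(X,F)$. Thus $\operatorname{Ext}^1(X,F)$ is a finite dimensional $\Lambda$-module on which all nonzero elements act bijectively. It therefore vanishes, and the claim follows.

If $X$ is indecomposable with $r(X)>0$, then some $F_n$ embeds in $X$, by (IV.2). By induction on $r$, every object has a subobject in $\mathcal H'$ with quotient orthogonal to $\mathcal H'$. So $\mathcal H'$ is a direct summand of the connected category $\mathcal H$. ∎

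*End of the proof of Theorem IV.* Consider the objects which, for every $n_0$, are quotients of finite sums of objects $F_n$ with $n\ge n_0$. By (IV.3) this class is closed under extensions. By (IV.2) it contains the points.

A nonzero subobject of $F$ contains a copy of $F_n$ for every large $n$, with quotient in $\mathcal H_0$. So by (IV.3) it belongs to the class as well. By Lemma IV.3.1 the class is all of $\mathcal H$.

Together with (IV.3), this says that $(F,\sigma^{-1})$ is an ample pair in the noetherian category $\mathcal H$. By [AZ, Theorem 4.5], the ring
$$R=\bigoplus_{n\ge0}\operatorname{Hom}(\sigma^nF,F)=\bigoplus_{n\ge0}\Lambda_nz^n$$
is right noetherian and $\mathcal H\cong\operatorname{qgr}(R)$. So $R$ is a finitely generated graded domain of Gelfand–Kirillov dimension two.

By [AS, Theorem 0.1], the degree zero part of the graded quotient ring of such a domain is commutative. It contains $\Lambda$, so $R$ is commutative. By [RV, Proposition III.2.3], a connected hereditary category $\operatorname{qgr}(R)$ with $R$ commutative is either a module category over a finite dimensional algebra or some $\operatorname{coh}(\mathcal O)$.

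Since $F$ has infinite length, we are in the second case. As there are no exceptional objects, $\mathcal O$ is a maximal order and the genus is positive. So $\mathcal H$ is the category of coherent sheaves on the curve. ∎

## V. The classification and its applications

In this chapter we combine the preceding results to prove the theorems stated in the introduction.

### V.1. Proof of Theorem A

Let $\mathcal C$ be connected and finitely generated. By [vR, Theorem 1], a connected numerically finite hereditary category with Serre duality is of type (b) or (c), or is derived equivalent to a tube. Tubes are not saturated [RV, Lemma V.1.1]. So it suffices to show that $\mathcal C$ is of type (a), or else saturated and numerically finite.

We may therefore assume that $\mathcal C$ has no full exceptional sequence. By Corollaries II.2.4 and III.2.3, it has a reduction $\mathcal C'\ne0$ without exceptional objects. Then $\mathcal C'$ has no nonzero projectives, so $L:\mathcal C\to\mathcal C'$ is exact with kernel $\mathcal B={}^\perp\mathcal C'$. By Lemma I.3.1, $\mathcal B\cong\operatorname{rep}(Q_0)$ for a finite quiver $Q_0$ without oriented cycles. The category $\mathcal C'$ is a finite direct sum of connected finitely generated categories.

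*Case 1. $\mathcal C'$ is a length category.*

Let $I$ be an injective cogenerator of $\mathcal B$. A quotient of $X\in\mathcal C$ lying in $\mathcal B$ has length at most $\hom(X,I)$. Dually, the subobjects of $X$ lying in $\mathcal B$ have bounded length.

Every ascending or descending chain of subobjects of $X$ becomes stationary after applying $L$. By these bounds it is itself stationary. So $\mathcal C$ is a length category. Its simple objects are composition factors of a generator, so $\mathcal C\cong\operatorname{nil}(Q)$ with $Q$ finite. Since there is no full exceptional sequence, $Q$ has an oriented cycle.

*Case 2. Some component $\mathcal C_1$ of $\mathcal C'$ is not a length category.*

By Theorem IV, $\mathcal C_1$ is derived equivalent to the coherent sheaves on a curve. Consider the Serre subcategory
$$\mathcal A=\{X\in\mathcal C\mid LX\in\mathcal C_1\}.$$
Its derived category has a semiorthogonal decomposition into $D^b(\mathcal C_1)$ and $D^b(\mathcal B)$. So $\mathcal A$ is saturated and numerically finite. It is not a length category, because it contains $\mathcal C_1$. By Lemma I.3.1 we have $\mathcal A=\mathcal C$. ∎

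### V.2. Proof of Theorem B

Any two indecomposable objects of $\mathcal C$ are joined by a finite zigzag of nonzero maps. A finite set of indecomposables joined in this way generates a connected wide subcategory. So part 1 follows from Theorem A.

Let $\mathcal C$ be noetherian. The subcategories of type (b) and (c) are then noetherian and saturated. By [RV, Theorem C], each of them is equivalent to some $\operatorname{rep}(Q)$ or some $\operatorname{coh}(\mathcal O)$.

Suppose that one of them, say $\mathcal C_0$, is not a length category. Then no larger one is a length category, so every larger one has the form $\operatorname{coh}(\mathcal O)$. By [El, Theorems D and E], a connected wide subcategory of $\operatorname{coh}(\mathcal O)$ which is not a length category is again of this form, over the same curve.

That curve is determined by $\mathcal C_0$. Indeed, its function field is the endomorphism ring of the simple object of $\mathcal C_0$ modulo the objects of finite length. This proves part 2. ∎

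### V.3. Proof of Theorem C

We apply Theorem IV to the connected finitely generated wide subcategories of $\mathcal C$.

Suppose first that one of them, $\mathcal C_0$, is not a length category. Then $\mathcal C_0$ and every larger such subcategory $\mathcal C_1$ are derived equivalent to curves of positive genus. The subcategory $D^b(\mathcal C_0)$ is saturated, hence admissible in $D^b(\mathcal C_1)$. The derived category of a curve of positive genus has no non-trivial semiorthogonal decomposition [Ok]. So $\mathcal C_0=\mathcal C_1$ for all $\mathcal C_1$, and $\mathcal C=\mathcal C_0$.

Otherwise each of these subcategories is $\operatorname{nil}(Q)$ for a quiver with $g_i\ge1$ loops at each vertex $i$. Let $X$ be a brick in one of them, with dimension vector $(d_i)$. Then
$$e(X)=1+\sum_i(g_i-1)d_i^2+\sum_{a:i\to j,\ i\ne j}d_id_j\ \ge\ \sum_id_i .$$
If the support has at least two vertices, the inequality follows by summing over a spanning tree of the support. If it is one vertex with at least two loops, it is clear. If it is one vertex with one loop, then $X$ is simple.

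Every finite chain of subobjects of $X$ lies in such a subcategory. So $X$ has length at most $e(X)$ in $\mathcal C$. Every object of $\mathcal C$ is filtered by bricks, namely by the simple objects of a subcategory containing it. Hence $\mathcal C$ is a length category. By (H4) it is equivalent to $\operatorname{nil}(Q)$, and since no simple object is exceptional, $Q$ has a loop at every vertex. ∎
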